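\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Fl}{\overline{\F}_\ell}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Extending local Galois representations to the rational numbers.\\
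An automorphic construction at the prime $2$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article shows that every mod~$\ell$ representation of the absolute Galois group of $\Q_p$, and every $\ell$-adic one with $\ell\neq p$, is the restriction of a finitely ramified representation of the absolute Galois group of~$\Q$. The same holds over any totally real field.

The main case is $p=2$, where some representations have no extension with soluble image. We observe that primitive representations of dyadic Galois groups are self-dual up to twist, and we extend them by constructing automorphic representations of definite unitary groups which are fixed, up to twist, by the outer automorphism.
\end{abstract}

\section{Introduction}\label{sec:introduction}

This article is about passing from local to global Galois representations when neither the base field nor the dimension is allowed to change. For a number field $K$ and a finite place~$v$, let $G_v\subset G_K$ be a decomposition group in the absolute Galois group. By the Grunwald--Wang theorem, every character of finite order of $G_v$ extends to~$G_K$. We settle the corresponding question for mod~$\ell$ representations, and for $\ell$-adic representations with $v\nmid\ell$, in any dimension.

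\begin{thm}\label{thm:main}
Let $K$ be a totally real field, for instance~$\Q$, and let $v$ be a place of $K$ above the prime~$p$. Let $k$ be either $\Fl$ for any prime~$\ell$, or $\Ql$ for a prime $\ell\neq p$. Then every continuous representation $r:G_v\to\GL_n(k)$ is the restriction of a continuous representation $G_K\to\GL_n(k)$ which is unramified outside a finite set of places.
\end{thm}

Nothing is assumed about the ramification, semisimplicity or self-duality of~$r$. For odd~$p$ the proof needs only Galois cohomology. The substance of the theorem is the case $p=2$, which no construction with soluble extensions can reach:

\begin{thm}\label{thm:insoluble}
Let $k$ be $\C$, $\Ql$ or $\Fl$, with $\ell$ odd. There is a continuous representation $G_{\Q_2}\to\GL_{16}(k)$ with finite image which has no continuous extension to $G_\Q$ with soluble image.
\end{thm}

Theorem~\ref{thm:main} may be seen as an analogue for linear representations of the Katz--Gabber extension theorem for the projective line~\cite{Katz}, without its control of ramification. Over number fields, earlier results are of three kinds. The Grunwald problem fixes a finite target group. For soluble groups it has been solved up to the Brauer--Manin obstruction by Demeio~\cite{Demeio}, following Harari~\cite{Harari}, Harpaz and Wittenberg~\cite{HW} and others. Theorem~\ref{thm:insoluble} shows that soluble targets do not suffice for our question. Secondly, arbitrary local data in a finite group can be realised after enlarging the base field \cite[Proposition~3.2]{Calegari}. Thirdly, automorphic forms with a prescribed supercuspidal component give global representations with a given irreducible local representation, up to twist, either at a split place of a CM field \cite{HT}, \cite{Chenevier}, or over $\Q$ under a self-duality hypothesis \cite{CC}, \cite{KLS}, \cite{ADSW}.

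We use the third technique. By induction it is enough to treat primitive representations, and for $p=2$ Koch's description of these~\cite{Koch} implies that they are self-dual up to a twist. However, the twist need not be a square, and we do not control the sign of the duality. We therefore prove an existence theorem, Theorem~\ref{thm:existence}, which allows any twist and either sign. The use of a twisted trace formula for such a purpose goes back to Chenevier and Clozel~\cite{CC}, and the isolation of a single conjugacy class to the simple trace formula of Deligne and Kazhdan~\cite{DKV}. We work on a compact quotient, so that the argument is short and does not need Arthur's classification.

Two cases are not covered. We do not treat $k=\overline{\Q}_p$. Moreover, our extensions at $p=2$ come from cohomological automorphic forms and are not Artin representations; we do not know whether every complex representation of $G_{\Q_2}$ extends to~$G_\Q$.

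The paper is organised as follows. Section~\ref{sec:cocycles} collects the tools from Galois cohomology. In Section~\ref{sec:primitive} we study primitive representations and extend them when $p$ is odd. The automorphic existence theorem is proved in Section~\ref{sec:existence} and applied to dyadic places in Section~\ref{sec:galois}. Section~\ref{sec:insoluble} contains the proof of Theorem~\ref{thm:insoluble}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:conclusion}.

\section{Extension of characters, cocycles and projective representations}\label{sec:cocycles}

Let $K$, $v$, $p$, $k$ be as in Theorem~\ref{thm:main}, and let $q$ be the cardinality of the residue field at~$v$. All Galois representations are continuous. We say that a linear or projective representation of $G_v$ \emph{extends} if it is the restriction of one of $G_K$ that is unramified almost everywhere. This depends only on its isomorphism class, and it is preserved by direct sums and tensor products. We use three classical facts.

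\begin{enumerate}[(1)]
\item\label{f:GW} (Grunwald--Wang, \cite[Chapter~X]{AT}.) Characters of finite order given at finitely many places are the restrictions of one character of finite order of~$G_K$. If they take values in $\Z/f\Z$, and either $f$ is prime or none of the places divides~$2$, then the global character can be chosen with values in $\Z/f\Z$.

\item\label{f:Tate} (Tate, \cite[\S6]{SerreOne}, \cite[\S2.1]{Patrikis}.) A homomorphism $G_K\to\PGL_n(k)$ which is unramified almost everywhere lifts to a homomorphism $G_K\to\GL_n(k)$ with the same property. A projective representation of $G_v$ with finite image has a lift with finite image.

\item\label{f:PT} (Poitou--Tate, \cite[\S9.2]{NSW}.) Let $M$ be a finite $G_K$-module with Cartier dual~$M^*$. If every class in $H^1(K,M^*)$ that is trivial at all places different from~$v$ is also trivial at~$v$, then $H^1(K,M)\to H^1(K_v,M)$ is surjective.
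\end{enumerate}

By (\ref{f:GW}), for any prime~$m$ there is a character of $G_K$ of order~$m$ which is trivial on $G_v$ and ramified at some place outside any given finite set. We call such a character \emph{auxiliary}.

\begin{lem}\label{lem:basic}
\begin{enumerate}[(a)]
\item Every character $G_v\to k^\times$ extends.
\item If the projectivisation of $r$ extends, then $r$ extends.
\item For every finite extension $L/K_v$ there is a totally real extension $F/K$ with $F\otimes_KK_v\cong L$. If a representation $s$ of $G_L$ extends to~$G_F$, then $\Ind_{G_L}^{G_v}s$ extends to~$G_K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For characters of finite order this is (\ref{f:GW}); if $k=\Fl$, one takes the prime-to-$\ell$ part of the global character. If $k=\Ql$, any character is the product of one of finite order and an unramified one sending Frobenius to a principal unit. As $v\nmid\ell$, Frobenius at~$v$ generates an open subgroup of the Galois group of the cyclotomic $\Z_\ell$-extension of~$K$. The principal units of $\Ql$ form a divisible group, so the unramified character extends to this Galois group.

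(b) By (\ref{f:Tate}) some twist of $r$ by a character extends. Now use~(a).

(c) Take a monic polynomial over $K$ which is close at~$v$ to a defining polynomial of~$L$, and close at each real place to a polynomial with distinct real roots. By Krasner's lemma it defines a suitable~$F$. Since $F$ has only one place above~$v$, Mackey's formula gives the second assertion.
\end{proof}

\begin{lem}\label{lem:cocycle}
Let $M$ be a finite $G_K$-module, and let $\Delta_v\subset\Delta$ be the images of $G_v\subset G_K$ in $\mathrm{Aut}(M^*)$. Every $1$-cocycle $G_v\to M$ extends to a $1$-cocycle $G_K\to M$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\Delta_v$ is cyclic;
\item $M$ is a representation over a finite field and $\Delta$ contains a scalar different from~$1$.
\end{enumerate}
\end{lem}

\begin{proof}
Coboundaries extend, so it suffices to check the hypothesis of~(\ref{f:PT}). Let $c\in H^1(K,M^*)$ be trivial away from~$v$. On the kernel of $G_K\to\Delta$ it is a homomorphism that kills almost all Frobenius elements, hence zero. So $c$ is inflated from~$\Delta$. Every cyclic subgroup of $\Delta$ is a decomposition group at a place different from~$v$, and inflation is injective in degree~$1$. Thus $c$ vanishes on every cyclic subgroup of~$\Delta$, which settles~(i). In case~(ii) the scalar $z\neq 1$ is central, so $H^1(\Delta,M^*)$ is killed by the unit $z-1$.
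\end{proof}

\section{Primitive representations of local Galois groups}\label{sec:primitive}

An abelian subgroup $V\subset\PGL_n(k)$ carries an alternating pairing with values in~$k^\times$, given by commutators of lifts. If this pairing is nondegenerate, lifts of distinct elements of $V$ are linearly independent. Suppose in addition that $V$ is an elementary abelian $p$-group of order~$n^2$. Then the lifts form a basis of $M_n(k)$, which is therefore the twisted group algebra determined by the pairing. By the Skolem--Noether theorem, any two embeddings of $V$ in $\PGL_n(k)$ with this pairing are conjugate. Moreover $V$ is its own centraliser, and its normaliser $\cN$ satisfies $\cN/V=\Sp(V)$.

In the rest of this section $k=\Ql$ with $\ell\neq p$, and $r:G_v\to\GL_n(k)$ has finite image, with $n>1$. We assume that $r$ is \emph{primitive}, that is, irreducible and not induced from a proper open subgroup. Let $\Gamma\subset\PGL_n(k)$ be its projective image, $V\subset\Gamma$ the image of wild inertia, and $T=\Gamma/V$.

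\begin{thm}[Koch \cite{Koch}; see also \cite{Buhler}]\label{thm:Koch}
The group $V$ is an elementary abelian $p$-group of order~$n^2$ with nondegenerate commutator pairing. It has no nonzero totally isotropic subgroup that is stable under~$T$.
\end{thm}

\begin{lem}\label{lem:vanishing}
We have $H^i(T,V)=0$ for all $i\geq0$, and the centraliser of $\Gamma$ in $\PGL_n(k)$ is trivial.
\end{lem}

\begin{proof}
The group $T$ has a normal subgroup of order prime to~$p$ with cyclic quotient. Hence it has a normal subgroup $O$ of order prime to~$p$ such that $T/O$ is a $p$-group. If $V^O\neq0$, then $T/O$ fixes a nonzero vector of~$V^O$. This vector spans a stable isotropic line, contrary to Theorem~\ref{thm:Koch}. So $V^O=0$ and $H^i(T,V)=H^i(T/O,V^O)=0$. The centraliser of $\Gamma$ lies in~$V$, so it equals $V^T=0$.
\end{proof}

\begin{prop}\label{prop:odd}
If $p$ is odd, then $r$ extends.
\end{prop}

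\begin{proof}
The central element $-1$ of $\Sp(V)$ shows that $H^2(\Sp(V),V)=0$, so $\cN=V\rtimes\Sp(V)$. The projectivisation of $r$ is thus given by a tamely ramified homomorphism $t_v:G_v\to\Sp(V)$ and a cocycle $c_v:G_v\to V$.

The tame quotient of $G_v$ is the semidirect product of tame inertia and the closed subgroup generated by a Frobenius lift. Hence $t_v$ factors as
\[
G_v\longrightarrow \Z/e\Z\rtimes\Z/f\Z\longrightarrow\Sp(V),
\]
where $p\nmid e$, the generator of $\Z/f\Z$ acts by multiplication by~$q$, and $G_v\to\Z/f\Z$ is unramified. Since $p$ is odd, this last character extends to $G_K\to\Z/f\Z$ by~(\ref{f:GW}). This makes $M=\Z/e\Z$ a $G_K$-module for which $M^*$ is unramified at~$v$. By Lemma~\ref{lem:cocycle}~(i) the cocycle $G_v\to M$ extends. So $t_v$ extends to a homomorphism $t:G_K\to\Sp(V)$.

Multiply $t$ by an auxiliary quadratic character that is ramified at a place where $t$ and $\mu_p$ are unramified. Then the image of $G_K$ on $V^*$ contains~$-1$, and $c_v$ extends by Lemma~\ref{lem:cocycle}~(ii). We conclude by Lemma~\ref{lem:basic}~(b).
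\end{proof}

For $p=2$ this proof breaks down at the extension of the character $G_v\to\Z/f\Z$. In compensation we have the following property.

\begin{prop}\label{prop:selfdual}
If $p=2$, then $n$ is even and $r\cong r^\vee\otimes\eta$ for a character $\eta$ of~$G_v$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:Koch}, $n$ is a power of~$2$. The embedding $g\mapsto{}^tg^{-1}$ of $\Gamma$ in $\PGL_n(k)$ inverts the commutator pairing on~$V$. As this pairing takes the values~$\pm1$, it is unchanged. So the embedding is conjugate to a homomorphism $j:\Gamma\to\PGL_n(k)$ that is the identity on~$V$.

For $g\in\Gamma$, the elements $j(g)$ and $g$ induce the same automorphism of~$V$. Hence $c(g)=j(g)g^{-1}$ lies in~$V$. The map $c$ is a cocycle that factors through~$T$, so it is a coboundary by Lemma~\ref{lem:vanishing}. This means that $j$ is conjugation by an element of~$V$. Thus $r$ and $r^\vee$ have conjugate projectivisations.
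\end{proof}

\section{Automorphic representations fixed by the outer automorphism}\label{sec:existence}

The aim of this section is Theorem~\ref{thm:existence}, which is the only result from it that is used later.

Let $E/K$ be a totally imaginary quadratic extension in which $v$ splits, and let $w$ be a place of $E$ above~$v$. Write $\A$ for the adeles of~$K$ and $\A^v$ for the adeles away from~$v$. Let $n$ be even, and let
\[
G=\U(n)=\{g\in\mathrm{Res}_{E/K}\GL_n:{}^t\bar g\,g=1\},\qquad\theta(g)=\bar g={}^tg^{-1}.
\]
The group $G$ is compact at every infinite place, so $G(K)\backslash G(\A)$ is compact. We use $w$ to identify $G(K_v)$ with $\GL_n(K_v)$.

\begin{thm}\label{thm:existence}
Let $\pi$ be an irreducible supercuspidal representation of $\GL_n(K_v)$ with $\pi\cong\pi^\vee\otimes(\eta\circ\det)$ for a character $\eta$ of~$K_v^\times$. There exist an irreducible automorphic representation $\sigma$ of $G(\A)$ and a character $\omega_0$ of $\U(1)(K)\backslash\U(1)(\A)$ such that
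\begin{enumerate}[(i)]
\item $\sigma_v$ is an unramified twist of~$\pi$, and
\item $\sigma\cong(\sigma\circ\theta)\otimes(\omega_0\circ\det)$.
\end{enumerate}
\end{thm}

We choose $\omega_0$ at once. The group of units of $K_v^\times=\U(1)(K_v)$ embeds as a closed subgroup of $\U(1)(K)\backslash\U(1)(\A)$. So there is a unitary character $\omega_0$ of the latter with $\omega_{0,v}=\eta\nu^2$, where $\nu$ is unramified. After replacing $\pi$ by $\pi\otimes(\nu\circ\det)$, we may assume that $\omega_{0,v}=\eta$. Put $\omega=\omega_0\circ\det$, and note that $\omega\circ\theta=\omega^{-1}$.

\subsection{Twisted conjugacy classes}\label{sub:classes}

Let $K'$ be $K$ or one of its completions, and let $E'=E\otimes_KK'$. The \emph{twisted conjugates} of $\gamma\in G(K')$ are the elements $\theta(x)^{-1}\gamma x$. Attach to $\gamma$ the antilinear map $J_\gamma:y\mapsto\overline{\gamma y}$ of~$E'^n$. Twisted conjugation of $\gamma$ by~$x$ replaces $J_\gamma$ by $x^{-1}J_\gamma x$. The matrix $s=J_\gamma^2=\bar\gamma\gamma$ commutes with~$J_\gamma$, so its characteristic polynomial has coefficients in~$K'$. We call $\gamma$ \emph{regular} if this polynomial is separable and does not vanish at~$\pm1$. This condition is Zariski open. It is satisfied by a general element of $\mathrm{SO}(2)^{n/2}$, so the regular elements are dense.

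Let $\gamma$ be regular. Then $L=K'[s]$ is an \'etale algebra of degree~$n$. The commutant of $s$ in $M_n(E')$ is $L\otimes_{K'}E'$, so the commutant of $J_\gamma$ is~$L$. The adjoint of $s$ for the hermitian form is~$s^{-1}$, and $L$ is a quadratic \'etale algebra over $L^+=K'[s+s^{-1}]$. Hence the twisted centraliser of $\gamma$ is the torus
\[
S_\gamma=\ker\big(N_{L/L^+}:\mathrm{Res}_{L/K'}\mathbb{G}_m\to\mathrm{Res}_{L^+/K'}\mathbb{G}_m\big).
\]
On $L$ the determinant is $N_{L/K'}$, so it is trivial on~$S_\gamma$. For regular $\gamma\in G(K_v)$ and $f_v\in C_c^\infty(G(K_v))$ we may therefore form the orbital integral
\[
O_\gamma(f_v)=\int_{S_\gamma(K_v)\backslash G(K_v)}f_v(\theta(x)^{-1}\gamma x)\,\omega(x)\,dx.
\]
For regular $\gamma\in G(K)$ and $f^v\in C_c^\infty(G(\A^v))$ we define $O_\gamma(f^v)$ in the same way. With the usual normalisation of measures, $O_\gamma(f_v)$ is locally constant on the regular set. We refer to~\cite{MW} for this and for the twisted Weyl integration formula.

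\subsection{The test function at $v$}

\begin{lem}\label{lem:test}
There are $f_v\in C_c^\infty(G(K_v))$ and a regular $\gamma_v\in G(K_v)$ such that $O_{\gamma_v}(f_v)\neq0$, and such that $f_v$ acts by zero on every irreducible smooth representation that is not an unramified twist of~$\pi$.
\end{lem}

\begin{proof}
As $\pi\circ\theta\cong\pi^\vee$, there is an invertible operator $A$ on the space of $\pi$ with $A\pi(g)=\omega(g)\pi(\theta(g))A$. The distribution $f\mapsto\tr(A\pi(f))$ is nonzero, since the operators $\pi(f)$ include all smooth operators of finite rank. Choose $f_v$ on which it does not vanish. The Bernstein component of $\pi$ defines a direct factor of the Hecke algebra~\cite{Bernstein}. Replacing $f_v$ by its projection to this factor, we obtain the last property without changing $\pi(f_v)$.

By Clozel's theorem \cite[Theorem~1]{Clozel}, characters of irreducible admissible representations of possibly disconnected reductive $p$-adic groups are locally integrable functions. Apply this to $(\GL_n\times\GL_1)\rtimes\Z/2\Z$, with involution $(g,a)\mapsto({}^tg^{-1},a\det g)$, and to the extension of $\pi\boxtimes\eta$ defined by a multiple of~$A$. It follows that our distribution is given by a locally integrable function~$\Theta$. The defining property of $A$ gives $\Theta(\theta(x)^{-1}gx)=\omega(x)\Theta(g)$. The Weyl integration formula now expresses $\tr(A\pi(f_v))$ as an integral of $\Theta(\gamma)O_\gamma(f_v)$ over regular twisted classes. So one of these orbital integrals is nonzero.
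\end{proof}

\subsection{A rational class that is determined away from $v$}

The orbital integrals of $f_v$ need not be positive, so rational classes that differ only at~$v$ could cancel in the trace formula. The next lemma excludes this.

\begin{lem}\label{lem:class}
There is a regular $\gamma\in G(K)$ such that $O_\gamma(f_v)\neq0$, and such that every $\delta\in G(K)$ which is twisted conjugate to $\gamma$ under $G(\A^v)$ is twisted conjugate to $\gamma$ under~$G(K)$.
\end{lem}

\begin{proof}
Write the algebra $L^+$ attached to $\gamma_v$ as a product of fields, of degrees $n_1/2,\dots,n_m/2$ over~$K_v$. The corresponding idempotents are self-adjoint and commute with~$J_{\gamma_v}$. They give a $J_{\gamma_v}$-stable orthogonal decomposition of $(E\otimes_K K_v)^n$ into free modules of ranks $n_1,\dots,n_m$. Since $v$ splits in~$E$, the group $G(K_v)$ acts transitively on the orthogonal decompositions with these ranks. After a twisted conjugation, which multiplies the orbital integral by a nonzero number, we may thus assume that $\gamma_v$ lies in the block diagonal subgroup $\prod_i\U(n_i)(K_v)$.

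Unitary groups are rational varieties, so they satisfy weak approximation. Choose $\gamma\in\prod_i\U(n_i)(K)$ close to~$\gamma_v$. Then $\gamma$ is regular and $O_\gamma(f_v)\neq0$. Its algebras decompose as $L=\prod_iL_i$ and $L^+=\prod_iL_i^+$, and by Krasner's lemma each $L_i^+\otimes_KK_v$ is a field. So $L_i^+$ is a number field with exactly one place above~$v$.

Let $\delta$ be as in the statement. The variety of those $x\in G$ with $\theta(x)^{-1}\gamma x=\delta$ is a torsor under~$S_\gamma$. It defines a class in
\[
H^1(K,S_\gamma)=\prod_i(L_i^+)^\times/N_{L_i/L_i^+}(L_i^\times)
\]
which is trivial away from~$v$. The $i$-th component of this class is a local norm at all places of $L_i^+$ except possibly one. By the product formula it is a local norm everywhere, and by Hasse's norm theorem it is a norm. Hence the torsor has a $K$-point.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}

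Let $R$ be the right regular representation on $L^2(G(K)\backslash G(\A))$. Define a unitary operator $W$ on this space by $(W\phi)(x)=\omega(x)\phi(\theta(x))$. Then
\begin{equation}\label{eq:intertwine}
WR(g)=\omega(g)R(\theta(g))W\qquad(g\in G(\A)).
\end{equation}
For $f\in C_c^\infty(G(\A))$ the operator $WR(f)$ is of trace class, because the quotient is compact. Integrating its kernel over the diagonal gives
\begin{equation}\label{eq:trace}
\tr(WR(f))=\int_{G(K)\backslash G(\A)}\ \sum_{\delta\in G(K)}f(\theta(x)^{-1}\delta x)\,\omega(x)\,dx.
\end{equation}

Fix a compact set $\Omega$ with $G(K)\Omega=G(\A)$. For any compact $C\subset G(\A)$ the set $G(K)\cap\theta(\Omega)C\Omega^{-1}$ is finite. This has two consequences. First, only finitely many twisted classes of $G(K)$ have an adelic orbit that meets~$C$. Secondly, if $\delta\in G(K)$ has twisted centraliser~$S_\delta$, then the map $x\mapsto\theta(x)^{-1}\delta x$ is proper on $S_\delta(K)\backslash G(\A)$. It therefore induces a closed embedding of $S_\delta(\A)\backslash G(\A)$ in~$G(\A)$. Fixing the component at~$v$, we obtain a closed embedding
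\begin{equation}\label{eq:embedding}
S_\delta(\A^v)\backslash G(\A^v)\longrightarrow G(\A^v).
\end{equation}

Take $f_v$ and $\gamma$ from Lemmas \ref{lem:test} and~\ref{lem:class}, and let $C^v$ be a compact neighbourhood of $\gamma$ in $G(\A^v)$. Finitely many rational classes other than that of $\gamma$ have an adelic orbit meeting $\mathrm{supp}(f_v)\times C^v$. Their orbits under $G(\A^v)$ are closed, and by Lemma~\ref{lem:class} they do not contain~$\gamma$. Shrink $C^v$ so that it meets none of them. By \eqref{eq:embedding} for $\delta=\gamma$, we can shrink it further so that $\theta(x)^{-1}\gamma x\in C^v$ implies $\mathrm{Re}\,\omega(x)>0$ for $x\in G(\A^v)$.

Let $f^v\geq0$ be a smooth function supported in $C^v$ with $f^v(\gamma)>0$, and put $f=f_vf^v$. Then $O_\gamma(f^v)$ has positive real part, and only the class of $\gamma$ contributes to~\eqref{eq:trace}. Hence
\[
\tr(WR(f))=\vol\big(S_\gamma(K)\backslash S_\gamma(\A)\big)\,O_\gamma(f_v)\,O_\gamma(f^v)\neq0.
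\]

On the other hand, $L^2(G(K)\backslash G(\A))$ is the Hilbert sum of its isotypic components. The operator $R(f)$ preserves each of them, and $W$ permutes them by~\eqref{eq:intertwine}. Only the components fixed by $W$ contribute to the trace. So there is a $\sigma$ whose component is fixed by~$W$ and for which $\sigma(f)\neq0$. The first property gives~(ii), by~\eqref{eq:intertwine}. The second gives~(i), by Lemma~\ref{lem:test}.\qed

\section{The attached Galois representations and their descent}\label{sec:galois}

In this section $p=2$, the prime $\ell$ is odd, and $E=K(\sqrt{-7})$. The place $v$ splits in~$E$ because $2$ splits in $\Q(\sqrt{-7})$. Fix an isomorphism $\Ql\cong\C$ and an element $c\in G_K\setminus G_E$. We write $\rec$ for the local Langlands correspondence~\cite{HT}. It matches supercuspidal representations with irreducible representations of the Weil group, and it is compatible with duals and twists.

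Call a finite place $u$ of $E$ \emph{split} if the rational prime below it splits in $\Q(\sqrt{-7})$. These places have density one. For such a place, write $\sigma_u$ for the component of an automorphic representation $\sigma$ of $G(\A)$ at the place below~$u$, regarded as a representation of $\GL_n(E_u)$.

We use the following known result \cite[Theorem~2.3]{Guerberoff}. It rests on base change from $G$ to $\GL_n$ over~$E$, for which see \cite{Labesse} and, including the case $K=\Q$, \cite{Shin}.

\begin{thm}\label{thm:attached}
For every irreducible automorphic representation $\sigma$ of $G(\A)$ there is a semisimple representation $\rho_\sigma:G_E\to\GL_n(\Ql)$, unramified almost everywhere, such that for all split places $u\nmid\ell$
\[
\WD(\rho_\sigma|_{G_u})^{\mathrm{ss}}\cong\rec\big(\sigma_u\otimes|\det|^{(1-n)/2}\big)^{\mathrm{ss}}.
\]
\end{thm}

Here $\WD$ denotes the associated Weil--Deligne representation, and $\mathrm{ss}$ the semisimplification of the underlying representation of the Weil group. In the same way class field theory attaches a character $\rho_{\omega_0}$ of $G_E$ to a character $\omega_0$ of $\U(1)(K)\backslash\U(1)(\A)$.

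\begin{prop}\label{prop:two}
Every primitive representation $r:G_v\to\GL_n(\Ql)$ with finite image and $n>1$ extends.
\end{prop}

\begin{proof}
Let $\pi$ be the supercuspidal representation that corresponds to~$r$. By Proposition~\ref{prop:selfdual}, Theorem~\ref{thm:existence} applies to~$\pi$. It gives $\sigma$ and~$\omega_0$, and we put $\rho=\rho_\sigma$. By property~(i), the semisimplification of $\WD(\rho|_{G_w})$ is an unramified twist of~$r$. As $r$ is irreducible, $\rho|_{G_w}$ itself is such a twist. We identify $G_w$ with~$G_v$. After a conjugation, the projectivisation $\tilde\rho$ of $\rho$ then restricts to that of~$r$.

For a split place~$u$ we have $\sigma_{cu}=\sigma_u\circ\theta$, under the identification of both $E_u$ and $E_{cu}$ with the completion of~$K$. So property~(ii) says that $\sigma_u\cong\sigma_{cu}\otimes(\omega_{0,u}\circ\det)$. By the Chebotarev and Brauer--Nesbitt theorems, $\rho\cong\rho^c\otimes\rho_{\omega_0}$. Hence there is $B\in\PGL_n(\Ql)$ with
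\[
\tilde\rho(cgc^{-1})=B\tilde\rho(g)B^{-1}\qquad(g\in G_E).
\]
The element $B^{-2}\tilde\rho(c^2)$ centralises the image of~$\tilde\rho$, and in particular the projective image of~$r$. By Lemma~\ref{lem:vanishing} it is trivial. Therefore the rule $\tilde\rho(gc)=\tilde\rho(g)B$ extends $\tilde\rho$ to a continuous homomorphism on~$G_K$, which is unramified almost everywhere. Lemma~\ref{lem:basic}~(b) finishes the proof.
\end{proof}

\section{A representation without soluble extension}\label{sec:insoluble}

In this section we prove Theorem~\ref{thm:insoluble}, and $k$ is as in that theorem. The obstruction is Wang's theorem that $2$ is not inert in any cyclic extension of $\Q$ of degree~$8$ \cite{Wang}.

Let $V=\F_{256}$, with the nondegenerate alternating pairing $(-1)^{\mathrm{Tr}(xy^{16})}$, where the trace is taken to~$\F_2$. Embed $V$ in $\PGL_{16}(k)$ with this commutator pairing, and let $\cN$ be its normaliser. The group
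\[
T=\mu_{17}\rtimes\mathrm{Gal}(\F_{256}/\F_2)
\]
is contained in $\Sp(V)$. Since $2$ has order~$8$ modulo~$17$, the subgroup $\mu_{17}$ acts irreducibly on~$V$, and $H^i(T,V)=0$ for all~$i$. So the preimage $\Gamma$ of $T$ in $\cN$ is $V\rtimes T$.

There is a tamely ramified surjection $G_{\Q_2}\to T$ that maps inertia onto~$\mu_{17}$. By the local Euler characteristic formula, $H^1(\Q_2,V)\neq0$. A nonzero class is not inflated from~$T$, and $V$ is irreducible, so the class defines a surjection $G_{\Q_2}\to\Gamma$. Let $r$ be a lift of it with finite image, which exists by Tate's theorem.

The representation $r$ is primitive. Indeed, $V$ acts transitively on any system of imprimitivity, since its lifts span $M_{16}(k)$. The kernel of this action is $T$-stable of index at most~$16$, so it equals~$V$.

\begin{proof}[Proof of Theorem~\ref{thm:insoluble}]
Suppose that $\rho:G_\Q\to\GL_{16}(k)$ extends $r$ and has soluble image. Let $\Gamma'\supset\Gamma$ be its projective image, and let $D$ be the last nontrivial term of the derived series of~$\Gamma'$. The centre of the preimage of $D$ in $\GL_{16}(k)$ is abelian and normalised by the primitive group $\rho(G_\Q)$, so it consists of scalars. Hence the commutator pairing on $D$ is nondegenerate, and $D$ is finite. The pairing takes values in~$\mu_{16}$, as one sees from determinants, so $D$ is a $2$-group. Therefore $V$ centralises a nontrivial element of~$D$, that is, $D\cap V\neq1$. By irreducibility $V\subset D$, and then $D=V$ because $D$ is abelian.

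Thus $\Gamma'\subset\cN$, and $T'=\Gamma'/V$ is a soluble group with $T\subset T'\subset\Sp_8(\F_2)$. Let $\Phi$ be its Fitting subgroup. Its order is odd, since $T'$ acts faithfully and irreducibly in characteristic~$2$. We have
\[
|\Sp_8(\F_2)|=2^{16}\cdot3^5\cdot5^2\cdot7\cdot17,
\]
and each of $3$, $5$, $7$ has order~$16$ modulo~$17$. So $\mu_{17}$ acts trivially on the Frattini quotients of the Sylow $3$-, $5$- and $7$-subgroups of~$\Phi$, and hence on these subgroups. The Sylow $17$-subgroup of $\Phi$ is trivial or equal to~$\mu_{17}$. Thus $\mu_{17}$ centralises~$\Phi$. In a finite soluble group the Fitting subgroup contains its centraliser. So $\mu_{17}$ is a Sylow subgroup of~$\Phi$, and it is normal in~$T'$.

Conjugation on $\mu_{17}$ now gives a character $G_\Q\to(\Z/17\Z)^\times$. Conjugate elements have the same eigenvalues on~$V$, so the image lies in the subgroup generated by~$2$, which is cyclic of order~$8$. On $G_{\Q_2}$ the character is unramified and has order~$8$. This contradicts Wang's theorem.
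\end{proof}

\section{Conclusion}\label{sec:conclusion}

We now deduce Theorem~\ref{thm:main} from the preceding results, in four steps.

\medskip
\noindent\emph{Irreducible representations over $\Ql$ with finite image.}
Such a representation is induced from a primitive representation of $G_L$ for a finite extension $L/K_v$. Choose a totally real field $F$ as in Lemma~\ref{lem:basic}~(c). The primitive representation extends to $G_F$ by Lemma~\ref{lem:basic}~(a), Proposition~\ref{prop:odd} or Proposition~\ref{prop:two}, applied over~$F$. So the induced representation extends to~$G_K$.

\medskip
\noindent\emph{Arbitrary representations over $\Ql$.}
Let $\chi$ be the $\ell$-adic cyclotomic character. Choose $a\in K^\times$ of valuation~$1$ at~$v$, and let $\kappa:G_K\to\Z_\ell$ be a Kummer cocycle for the $\ell$-power roots of~$a$, so that $\kappa(gh)=\kappa(g)+\chi(g)\kappa(h)$. It maps inertia at~$v$ onto~$\Z_\ell$, so it vanishes on some Frobenius lift. The value of $\chi$ on that lift is~$q$, whose $\ell$-adic logarithm is nonzero. By Grothendieck's monodromy theorem and Frobenius semisimplification \cite[\S8]{Deligne}, on the Weil group we have
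\[
r(g)=\exp(\kappa(g)N)\,\exp(\log\chi(g)\,N')\,r_1(g).
\]
Here $r_1$ is a semisimple representation with finite image on inertia, $N$ and $N'$ are commuting nilpotent matrices, $N'$ commutes with~$r_1$, and $r_1(g)Nr_1(g)^{-1}=\chi(g)N$.

Let $\tau$ run over representatives of the irreducible constituents of $r_1$ modulo twisting by integral powers of~$\chi$. The twists $\tau\chi^i$ are pairwise non-isomorphic, as their determinants differ. Put $Y_\tau=\bigoplus_iY_\tau^i$ with $Y_\tau^i=\Hom(\tau\chi^i,r_1)$. Then $N$ maps $Y_\tau^i$ to $Y_\tau^{i+1}$, and $N'$ preserves~$Y_\tau^i$. Hence $r\cong\bigoplus_\tau\tau\otimes Y_\tau$, where $g$ acts on $Y_\tau$ by
\[
\exp(\kappa(g)N)\,\exp(\log\chi(g)\,N')\,\Big(\bigoplus_i\chi(g)^i\Big).
\]
This formula makes sense for all $g\in G_K$, and defines a representation which is unramified almost everywhere. Each $\tau$ is the twist of an irreducible representation with finite image by an unramified character. The character takes unit values, because the eigenvalues of $r$ are units. So $\tau$ extends by the first step and Lemma~\ref{lem:basic}~(a), and hence so does~$r$.

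\medskip
\noindent\emph{Irreducible representations over $\Fl$.}
The image of $r$ is a finite soluble group. If $\ell\neq p$, the Fong--Swan theorem \cite[Theorem~38]{SerreRep} lifts $r$ to an irreducible representation of this group over~$\Ql$. Extend the lift by the first step, and reduce a stable lattice. The restriction of this reduction to $G_v$ has semisimplification~$r$, so it is isomorphic to~$r$.

If $\ell=p$, we may assume by Lemma~\ref{lem:basic}~(c) that $r$ is primitive. Wild inertia acts trivially, so the image of inertia is a cyclic normal subgroup. By primitivity it consists of scalars. Hence the image of $r$ is abelian, $r$ is a character, and Lemma~\ref{lem:basic}~(a) applies.

\medskip
\noindent\emph{Arbitrary representations over $\Fl$.}
We argue by induction on the length. Let $r$ be an extension of $r_2$ by~$r_1$, both nonzero, and let $\rho_1$, $\rho_2$ extend $r_1$,~$r_2$. Let $\psi$ be an auxiliary character of prime order different from~$\ell$, ramified at a place $u$ where $\rho_1$, $\rho_2$ and $\mu_\ell$ are unramified. All these objects are defined over a finite field. Over that field put $M=\Hom(\rho_2\otimes\psi,\rho_1)$. Inertia at~$u$ acts on $M^*$ through a nontrivial group of scalars. By Lemma~\ref{lem:cocycle}~(ii), the cocycle $G_v\to M$ that defines $r$ extends to~$G_K$. The resulting extension of $\rho_2\otimes\psi$ by $\rho_1$ has finite image and restricts to~$r$. This completes the proof of Theorem~\ref{thm:main}.\qed

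\end{document}
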